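\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GS}{\mathfrak{S}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\title[Rationality of moduli spaces of hypersurfaces]{Linear slices and the rationality of moduli spaces of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E08, 14L24, 14J70, 13A50}
\keywords{Rationality, Moduli of hypersurfaces, Covariants, Invariant theory}

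\begin{abstract}
We prove that the moduli space of hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational, over any field of characteristic zero, for every $n\ge3$ and every $d\ge 8n+12$ prime to $n$. To our knowledge, apart from quadrics and cubic surfaces, no such moduli space was known to be rational for surfaces or in higher dimension. For plane curves we obtain all degrees $d\ge17$ prime to $3$. This settles the degrees $20$, $23$, $26$ and $32$, which were left open by B\"ohning, Graf von Bothmer and Kr\"oker. The proof evaluates a covariant along a linear slice and inverts the resulting parametric system. The covariant is built from the fixed point set of a symmetric group, and is chosen so that the system can be analysed by hand.
\end{abstract}

\maketitle

\begin{scriptsize}
\setcounter{tocdepth}{2}
\tableofcontents
\end{scriptsize}

\section*{Introduction}

\subsection*{Geometric motivation}

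A form of degree $d$ in $n$ variables defines a hypersurface in $\PP^{n-1}$. Let $E$ be the $n$-dimensional space of linear forms over a field $k$ of characteristic zero. The hypersurfaces of degree $d$ are classified, up to a change of coordinates, by a \emph{moduli space} $\MM_{n,d}$ with function field
\begin{equation*}
  k(\MM_{n,d})=k\big(\PP(S^{d}E)\big)^{\PGL(E)} .
\end{equation*}
It is a classical problem to decide whether this space is \emph{rational}, that is, whether all rational invariants of a hypersurface can be expressed through algebraically independent ones. Surveys can be found in \cite{Dol87,Boh09}.

The known answers, stated over $\mathbb{C}$, concern small $n$. Binary forms were settled by Katsylo and Bogomolov \cite{Kat84,BK85}. For plane curves, Shepherd-Barron treated $d\equiv1 \pmod 4$, and $d\equiv1\pmod 9$ with $d\ge19$ \cite{She88}. Katsylo treated the large multiples of $3$ and the quartics \cite{Kat89,Kat96}. B\"ohning and Graf von Bothmer then reached all large degrees \cite{BB10}. Together with Kr\"oker \cite{BBK09}, they proved that $\MM_{3,d}$ is rational except possibly for
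\begin{equation}\label{eq:list}
  d=6,\,7,\,8,\,11,\,12,\,14,\,15,\,16,\,18,\,20,\,23,\,24,\,26,\,32,\,48 .
\end{equation}
These two papers verify a rank condition by computer. For $n\ge4$ and $d\ge3$, the only case of rationality that we know of is that of cubic surfaces, which goes back to Clebsch and Salmon (see \cite{Bek82}).

When $d$ is prime to $n$, it is well known that $\MM_{n,d}$ becomes rational after multiplication by an affine space. In general, such a factor cannot be cancelled \cite{BCSS85}. The usual way to absorb it is to split the representation into two summands, and $S^{d}E$ is irreducible. We shall remove this factor in every dimension, as soon as $d$ exceeds a linear function of $n$.

\subsection*{The slice method in a nutshell}

Our method resembles the way Auffray, Kolev and Petitot \cite{AKP11} describe the symmetry classes of fourth-order harmonic tensors. They pass to the fixed point set of an isotropy group, evaluate the invariants on this \emph{linear slice}, and solve the parametric system so obtained by rational expressions. The outcome is a normal form on each stratum with finite monodromy group. On the generic stratum the isotropy is trivial, and there is no such slice.

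We work instead with a covariant $\phi:S^{d}E\to W$, where $W$ is a space of forms of small degree, and this gives access to the generic stratum. There are two steps.

First, we prescribe $\phi$ on a symmetric orbit. The sums of $n+1$ general $d$-th powers carry an action of the symmetric group $\GS_{n+1}$, which permutes the summands. A vector $P$ in the fixed point set of this group gives a covariant of degree $n+1$.

Second, we evaluate $\phi$ along a linear subspace $L$, made of forms divisible by a high power of one linear form. The system $\phi(b+a)=w$ is \emph{linear} in $a\in L$. If it has full rank, it is solved by rational expressions, and a normal form for $w$ yields a rational parametrization of $\MM_{n,d}$.

For $n=3$, the second step is the \emph{method of covariants} of Shepherd-Barron \cite{She88}, as developed in \cite{BB10,BBK09}. These papers are the closest to ours, and the use of $L$ is taken from them. The difficult point in that method is the rank condition. Our contribution is the choice of $P$. We take power sums in the fixed point set, or in its dual, and the rank can then be read off at the Fermat form in any dimension.

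\subsection*{Organization of the paper}

Section~\ref{sec:slices} sets up the framework and reduces rationality to the existence of a linear slice. In Section~\ref{sec:covariants} we construct the covariants and evaluate them. The parametric system is solved in Section~\ref{sec:systems}, for three families of covariants in turn. Section~\ref{sec:rationality} draws the consequences, and Section~\ref{sec:conclusion} lists the cases that remain. Appendix~\ref{app:polarization} recalls polarization. Appendix~\ref{app:quoted} states the two theorems that we use without proof.

\subsection*{Main results}

Over any field of characteristic zero, we prove the following.
\begin{itemize}
\item For $n\ge3$, $\gcd(n,d)=1$ and $d\ge 8n+12$, the space $\MM_{n,d}$ is rational (Theorem~\ref{thm:main}).
\item The moduli space of plane curves is rational in every degree $d\ge17$ prime to $3$. This removes $20$, $23$, $26$ and $32$ from the list \eqref{eq:list} (Theorem~\ref{thm:low}).
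\item The moduli space of surfaces in $\PP^{3}$ is rational in every odd degree $d\ge29$. That of threefolds in $\PP^{4}$ is rational in every degree $d\ge 29$ prime to $5$ (Theorem~\ref{thm:low}).
\end{itemize}

\subsection*{Notations}

Throughout, $n\ge3$, and $x_{1},\dotsc,x_{n}$ is a basis of $E$ of determinant $1$. We put $V=S^{d}E$ and $G=\PGL(E)$. The letter $W$ stands for $S^{e}E$ or $S^{e}E^{*}$. A \emph{covariant} is a homogeneous polynomial map $\phi:V\to W$ which commutes with $\SL(E)$. It is also called a \emph{contravariant} when $W=S^{e}E^{*}$. Its differential at $f$ is $D\phi_{f}$. A monomial is \emph{pure} if it is a power of one variable, and \emph{mixed} otherwise. A function \emph{vanishes to order $\nu$} at a point if all its derivatives of order less than $\nu$ vanish there. Varieties and maps are defined over $k$.

\section{Geometry of slices}
\label{sec:slices}

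The material of this section is essentially known. We give the proofs in the form that we need.

\subsection{Normal forms}

Let $X$ be a projective space on which $G$ acts. A \emph{frame} on $X$ is a rational map $\gamma:X\dashrightarrow G$ such that $\gamma(gx)=g\gamma(x)$. The point $\gamma(x)^{-1}x$ depends only on the orbit of $x$, and is its \emph{normal form}.

\begin{lem}\label{lem:normal}
Let $\gamma$ be a frame, defined on a non-empty $G$-stable open set $\Omega\subset X$, and let $\Sigma\subset\Omega$ be its fibre over the identity. Then $\Sigma$ is geometrically integral, $k(X)^{G}=k(\Sigma)$, and $\Sigma\times\Aff^{n^{2}-1}$ is rational.
\end{lem}

\begin{proof}
The action $G\times\Sigma\to\Omega$ is an equivariant isomorphism, with inverse $x\mapsto(\gamma(x),\gamma(x)^{-1}x)$. This gives the first two assertions. The third follows because $G$ is open in $\PP^{n^{2}-1}$.
\end{proof}

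\subsection{Existence of frames}

\begin{lem}\label{lem:frame}
If $e\ge3$ is prime to $n$, there is a frame on $\PP(W)$.
\end{lem}

\begin{proof}
Since $(n,e)\ne(3,3)$, Theorem~\ref{thm:generic} shows that the stabilizer in $\GL(E)$ of a general $w\in W$ is the group $\mu_{e}$ of scalar $e$-th roots of unity. Hence $\GL(E)/\mu_{e}$ acts generically freely on $W$.

Choose an integer $r$ with $1+rn\equiv0\pmod e$. Then $E\otimes\det^{r}$ is a representation of $\GL(E)/\mu_{e}$. By Theorem~\ref{thm:noname}, there are $n$ equivariant rational maps from $W$ to this representation which are independent at a general point. They are the columns of a rational map $M:W\dashrightarrow\GL(E)$ such that
\begin{equation*}
  M(gw)=(\det g)^{r}\,g\,M(w),\qquad g\in\GL(E).
\end{equation*}
Taking $g$ scalar, we see that the class of $M(w)$ in $G$ depends only on the class of $w$ in $\PP(W)$. This class is the required frame.
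\end{proof}

\begin{rem}\label{rem:coprime}
Coprimality is necessary. A frame on $\PP(S^{e}E)$ gives an equivariant rational map to $\PP(E)$. Written with coprime polynomials of degree $s$, this map is a non-zero covariant $S^{e}E\to E$. The action of the centre of $\SL(E)$ then forces $se\equiv1\pmod n$.
\end{rem}

\subsection{Linear slices}

Let $\phi:V\to W$ be a covariant. We call a subspace $L\subset V$ a \emph{linear slice for $\phi$} if
\begin{itemize}
\item[(S1)] $\phi(f+a)=\phi(f)+D\phi_{f}(a)$ for all $f\in V$ and $a\in L$;
\item[(S2)] $D\phi_{f}(L)=W$ for some $f\in V$.
\end{itemize}
Unlike the slices of \cite{AKP11}, $L$ will not be a fixed point set. It serves the same purpose: the coordinates along $L$ can be recovered rationally.

\begin{prop}\label{prop:criterion}
Let $e\ge3$ be prime to $n$, and let $d\ge e+3$. If some covariant $\phi:V\to W$ has a linear slice, then $\MM_{n,d}$ is rational.
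\end{prop}

\begin{proof}
After shrinking $L$, we may assume that $D\phi_{f}:L\to W$ is bijective for some $f$. By (S1), the map $A(f):=D\phi_{f}|_{L}$ depends only on the class of $f$ modulo $L$. Choose a complement $L'$ of $L$ in $V$. The set $U$ of those $b\in L'$ for which $A(b)$ is invertible is a non-empty open cone. For $b\in U$, the parametric system $\phi(b+a)=w$ has the unique solution
\begin{equation}\label{eq:solution}
  a=A(b)^{-1}\big(w-\phi(b)\big)\in L .
\end{equation}
So $(b,a)\mapsto(b,\phi(b+a))$ is an isomorphism $U\times L\to U\times W$. In particular $\phi$ is dominant.

Let $\gamma$ be a frame on $\PP(W)$, with domain $\Omega$, and let $\Sigma=\gamma^{-1}(1)$. Since $\phi$ is dominant, $\gamma\circ\phi$ is a frame on $\PP(V)$. It is defined at the points $[f]$ such that $\phi(f)\neq0$ and $[\phi(f)]\in\Omega$. Let $\Sigma'$ be its fibre over the identity in this open set. By Lemma~\ref{lem:normal}, $\Sigma'$ is integral and birational to $\MM_{n,d}$.

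Fix a non-zero linear form $y$ on $L'$ and put $U_{1}=U\cap\{y=1\}$. This is a dense open subset of an affine space of dimension $\dim V-\dim W-1$, and $U_{1}\times L$ is an open subset of $\PP(V)$. By \eqref{eq:solution}, the part of $\Sigma'$ in this open subset is isomorphic to $U_{1}\times\widehat{\Sigma}$, where $\widehat\Sigma\subset W\setminus\{0\}$ is the cone over $\Sigma$. This part is non-empty, hence dense in $\Sigma'$. As $\widehat{\Sigma}$ is birational to $\Sigma\times\Aff^{1}$, we conclude that
\begin{equation*}
  \MM_{n,d}\ \text{ is birational to }\ \Sigma\times\Aff^{\dim V-\dim W}.
\end{equation*}
By Lemma~\ref{lem:normal}, it only remains to check that $\dim V-\dim W\ge n^{2}-1$. The subspaces $x_{1}^{d-e}S^{e}E$ and $x_{2}^{e}S^{d-e}E$ of $V$ meet in a line. Therefore
\begin{equation*}
  \dim V-\dim W\ge\dim S^{d-e}E-1\ge\binom{n+2}{3}-1\ge n^{2}-1 . \qedhere
\end{equation*}
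\end{proof}

\subsection{Osculating subspaces}

Our slices will be the subspaces
\begin{equation*}
  L_{N}(p):=p^{d-N}S^{N}E\subset V,\qquad p\in E\setminus\{0\},\quad 0\le N\le d .
\end{equation*}
For $f\in V$, define a polynomial map $\Psi_{f}:E\to W$, homogeneous of degree $d$, by
\begin{equation*}
  \Psi_{f}(l):=D\phi_{f}(l^{d}).
\end{equation*}
Formula \eqref{eq:polar} of Appendix~\ref{app:polarization} shows that
\begin{equation}\label{eq:jets}
  D\phi_{f}\big(L_{N}(p)\big)=\text{the span of the derivatives of order}\le N\text{ of }\Psi_{f}\text{ at }p .
\end{equation}
The next lemma is the classical Wronskian argument.

\begin{lem}\label{lem:growth}
Suppose that $D\phi_{f}(V)=W$ and that $D\phi_{f}(L_{N}(q))$ has codimension $c$ in $W$, with $N+c\le d$. Then $D\phi_{f}(L_{N+c}(p))=W$ for some $p\in E\setminus\{0\}$.
\end{lem}

\begin{proof}
Let $F_{j}\subset W\otimes k(E)$ be the $k(E)$-span of the derivatives of order $\le j$ of $\Psi_{f}$. Its dimension is the largest rank of these derivatives at a point of $E$, so $\dim F_{N}\ge\dim W-c$.

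If $F_{j}=F_{j+1}$, then $F_{j}$ is stable under differentiation, and so it contains the derivatives of order $d$. These are constant and span $D\phi_{f}(V)=W$. Thus $\dim F_{j}$ increases strictly until it reaches $\dim W$. We get $\dim F_{N+c}=\dim W$, and a general $p$ is suitable.
\end{proof}

\section{Covariants attached to the symmetric group}
\label{sec:covariants}

From now on, $m\ge1$ and $e\ge3$ are integers such that
\begin{equation}\label{eq:parity}
  (n+1)m+e\ \text{ is even}.
\end{equation}

\subsection{The fixed point set}

Given $l_{0},\dotsc,l_{n}\in E$, put
\begin{equation*}
  \Delta_{j}=(-1)^{j}\det(l_{0},\dotsc,\widehat{l_{j}},\dotsc,l_{n}),\qquad
  \Pi=\Delta_{0}\Delta_{1}\dotsm\Delta_{n},\qquad u_{j}=\Delta_{j}l_{j} .
\end{equation*}
Cramer's rule reads $u_{0}+\dotsb+u_{n}=0$. Each $u_{j}$ has degree $1$ in each $l_{i}$, and $\Pi$ has degree $n$ in each $l_{i}$.

The group $H=\GS_{n+1}$ acts on $E_{0}=k^{n+1}/k(1,\dotsc,1)$ by permuting the images $\varepsilon_{0},\dotsc,\varepsilon_{n}$ of the standard basis. When $\Pi\ne0$, the rule $\varepsilon_{j}\mapsto u_{j}$ defines an isomorphism $u:E_{0}\to E$. Let $P$ belong to one of the fixed point sets $(S^{e}E_{0})^{H}$ or $(S^{e}E_{0}^{*})^{H}$. We transport it by $u$ and set
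\begin{equation*}
  \Phi(l_{0},\dotsc,l_{n}):=\Pi^{m}\,u_{*}P\in W .
\end{equation*}
This rational map commutes with $\SL(E)$. It is homogeneous in each $l_{i}$, of degree $nm+e$ in the first case and $nm-e$ in the second.

A transposition $\tau$ of the arguments replaces $\Delta_{j}$ by $-\Delta_{\tau(j)}$. It therefore replaces $u$ by $-u\circ\tau$ and $\Pi$ by $(-1)^{n+1}\Pi$. As $P$ is fixed by $\tau$, condition \eqref{eq:parity} shows that $\Phi$ is \emph{symmetric}.

When $\Phi$ is polynomial, of degree $d$ in each argument, it polarizes to a symmetric multilinear map $\widetilde\Phi:V^{n+1}\to W$ (Appendix~\ref{app:polarization}). We obtain the covariant
\begin{equation*}
  \phi(f):=\frac{1}{(n+1)!}\,\widetilde\Phi(f,\dotsc,f).
\end{equation*}

\subsection{Two explicit covariants}

In $(S^{e}E_{0})^{H}$ we take $P=\sum_{j}\varepsilon_{j}^{e}$. This gives
\begin{equation*}
  \Phi^{+}=\Pi^{m}\sum_{j=0}^{n}u_{j}^{e}\ \in S^{e}E,\qquad d=nm+e .
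\end{equation*}
We view $S^{e}E^{*}$ as the space of forms of degree $e$ in a point $z\in E$. Write $z=\sum_{i=0}^{n}z_{i}u_{i}$, where only the differences $z_{i}-z_{j}$ are determined by $z$. Our second choice is
\begin{equation*}
  \Phi^{-}(z)=\Pi^{m}\sum_{j=0}^{n}\Big(\sum_{i=0}^{n}(z_{i}-z_{j})\Big)^{e},\qquad d=nm-e,\quad m\ge e .
\end{equation*}

\begin{rem}
For $n=3$, the covariants of \cite{BB10} correspond to $P=\varepsilon_{0}\varepsilon_{1}\varepsilon_{2}\varepsilon_{3}$ and to its square. Lemma~\ref{lem:fermat} below fails for these two vectors.
\end{rem}

\subsection{Vanishing along the diagonals}

Put $\nu^{+}=(n-1)m$ and $\nu^{-}=(n-1)m-e$. Both numbers are positive.

\begin{lem}\label{lem:diagonal}
The maps $\Phi^{\pm}$ are polynomial. For any $p,l_{2},\dotsc,l_{n}\in E$, the map $\Phi^{\pm}$, regarded as a function of $(l_{0},l_{1})$, vanishes to order $\nu^{\pm}$ at $(p,p)$.
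\end{lem}

\begin{proof}
The $n-1$ determinants $\Delta_{2},\dotsc,\Delta_{n}$ vanish at $(p,p)$. So $\Pi$ vanishes there to order $n-1$, which settles the case of $\Phi^{+}$.

For $i\ne j$, let $\delta_{ij}(z)$ be the determinant of $z$ and of the $l_{r}$ with $r\ne i,j$. Applying $\delta_{ij}$ to $z=\sum_{r}(z_{r}-z_{j})u_{r}$, we find $\delta_{ij}(z)=\pm(z_{i}-z_{j})\Delta_{i}\Delta_{j}$. Hence
\begin{equation*}
  \Pi\,(z_{i}-z_{j})=\pm\,\delta_{ij}(z)\prod_{r\ne i,j}\Delta_{r}
\end{equation*}
is a polynomial. It vanishes to order $n-2$ at $(p,p)$. Indeed, if $i$ or $j$ lies in $\{0,1\}$, the product contains at least $n-2$ of the factors $\Delta_{2},\dotsc,\Delta_{n}$. Otherwise it contains $n-3$ of them, and $\delta_{ij}$ vanishes as well.

Now $\Phi^{-}$ is $\Pi^{m-e}$ times a form of degree $e$ in these polynomials. So it is polynomial and vanishes to order $(n-1)(m-e)+(n-2)e=\nu^{-}$.
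\end{proof}

\begin{cor}\label{cor:affine}
If $2N<\nu^{\pm}$, every subspace $L_{N}(p)$ satisfies \emph{(S1)} for $\phi^{\pm}$.
\end{cor}

\begin{proof}
Let $a,a'\in L_{N}(p)$. By \eqref{eq:polar}, applied to the first two arguments, $\widetilde\Phi(a,a',l_{2}^{d},\dotsc,l_{n}^{d})$ is a linear combination of derivatives of $\Phi$ of order at most $2N$ in $(l_{0},l_{1})$, taken at $(p,p)$. It is therefore zero. Since the $d$-th powers span $V$, the map $\widetilde\Phi$ vanishes whenever two of its arguments lie in $L_{N}(p)$. Expanding $\widetilde\Phi(f+a,\dotsc,f+a)$ gives (S1).
\end{proof}

We have $D\phi_{f}(a)=\widetilde\Phi(a,f,\dotsc,f)/n!$, and $\Phi$ vanishes when two arguments coincide. For a sum of powers $f=\sum_{i}y_{i}^{d}$, this gives
\begin{equation}\label{eq:psi}
  \Psi_{f}(l)=\sum_{i_{1}<\dotsb<i_{n}}\Phi(l,y_{i_{1}},\dotsc,y_{i_{n}}).
\end{equation}

\subsection{Evaluation on a basis}

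Let $y_{1},\dotsc,y_{n}$ be a basis of $E$, of determinant $\delta$. We evaluate $\Phi^{\pm}$ at $l_{0}=l=\sum t_{i}y_{i}$ and $l_{i}=y_{i}$. Then $\Delta_{0}=\delta$ and $\Delta_{i}=-\delta t_{i}$, so that
\begin{equation*}
  \Pi=(-1)^{n}\delta^{n+1}t_{1}\dotsm t_{n},\qquad u_{0}=\delta\sum_{i=1}^{n}t_{i}y_{i},\qquad u_{i}=-\delta t_{i}y_{i}\quad(i\ge1).
\end{equation*}
For $z=\sum\xi_{i}y_{i}$ we may take $z_{0}=0$ and $z_{i}=-\xi_{i}/(\delta t_{i})$. The inner sum of index $j\ge1$ in $\Phi^{-}$ is then $z_{1}+\dotsb+z_{n}-(n+1)z_{j}$, and that of index $0$ is $z_{1}+\dotsb+z_{n}$. Up to non-zero constant factors, the multinomial formula gives
\begin{equation}\label{eq:evaluation}
\begin{aligned}
  \Phi^{+}(l,y_{1},\dotsc,y_{n})&=(t_{1}\dotsm t_{n})^{m}\sum_{|\alpha|=e}\binom{e}{\alpha}c^{+}_{\alpha}\,t^{\alpha}\,y^{\alpha},\\
  \Phi^{-}(l,y_{1},\dotsc,y_{n})&=(t_{1}\dotsm t_{n})^{m}\sum_{|\alpha|=e}\binom{e}{\alpha}c^{-}_{\alpha}\,t^{-\alpha}\,\xi^{\alpha}.
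\end{aligned}
\end{equation}
Here $c^{+}_{\alpha}=1$ for a mixed monomial, $c^{+}_{\alpha}=1+(-1)^{e}$ for a pure one, and
\begin{equation*}
  c^{-}_{\alpha}=1+\sum_{j=1}^{n}(-n)^{\alpha_{j}} .
\end{equation*}
\emph{None of the integers $c^{-}_{\alpha}$ is zero.} For a pure monomial, $c^{-}_{\alpha}=n+(-n)^{e}\ne0$. For a mixed one, the number $s$ of zero exponents is at most $n-2$, and $c^{-}_{\alpha}\equiv1+s\not\equiv0\pmod n$.

\begin{lem}\label{lem:fermat}
Let $p\in E$ have no zero coordinate in the basis $y_{1},\dotsc,y_{n}$. Let $T\subset W$ be the span of the derivatives of order $\le e$ of the map $l\mapsto\Phi(l,y_{1},\dotsc,y_{n})$ at $p$.
\begin{enumerate}
\item For $\Phi^{-}$, and for $\Phi^{+}$ with $e$ even, $T=W$.
\item For $\Phi^{+}$ with $e$ odd, $T$ is the span of the mixed monomials in $y_{1},\dotsc,y_{n}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda$ be a linear form on $W$, and let $\lambda_{\alpha}$ be its value on the monomial $y^{\alpha}$ or $\xi^{\alpha}$. By \eqref{eq:evaluation}, $\lambda$ annihilates $T$ if and only if $(t_{1}\dotsm t_{n})^{m}\,q(t_{1}^{\pm1},\dotsc,t_{n}^{\pm1})$ vanishes to order $e+1$ at $p$, where
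\begin{equation*}
  q(\theta)=\sum_{|\alpha|=e}\binom{e}{\alpha}c^{\pm}_{\alpha}\lambda_{\alpha}\theta^{\alpha}.
\end{equation*}
The factor $(t_{1}\dotsm t_{n})^{m}$ is invertible near $p$, and the $t_{i}^{-1}$ are local coordinates there. So the condition says that the polynomial $q$, of degree at most $e$, vanishes to order $e+1$ at a point. This means $q=0$. Thus $T$ is spanned by the monomials for which $c^{\pm}_{\alpha}\ne0$.
\end{proof}

\section{Solution of the parametric system}
\label{sec:systems}

We now exhibit a linear slice in each of three cases. Condition \eqref{eq:parity} remains in force, and $e\ge3$ is assumed to be prime to $n$.

\subsection{Covariants of even order}

Take $\phi=\phi^{+}$ with $e$ even, and consider the Fermat form and the linear form
\begin{equation*}
  f_{0}=x_{1}^{d}+\dotsb+x_{n}^{d},\qquad p_{0}=x_{1}+\dotsb+x_{n}.
\end{equation*}
The sum \eqref{eq:psi} has the single term $\Psi_{f_{0}}(l)=\Phi(l,x_{1},\dotsc,x_{n})$. By \eqref{eq:jets} and Lemma~\ref{lem:fermat},
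\begin{equation}\label{eq:onto}
  D\phi_{f_{0}}\big(L_{e}(p_{0})\big)=W .
\end{equation}

\begin{prop}\label{prop:even}
If $e$ is even and $(n-1)m>2e$, then $\MM_{n,\,nm+e}$ is rational.
\end{prop}

\begin{proof}
The subspace $L_{e}(p_{0})$ satisfies (S1) by Corollary~\ref{cor:affine}, and (S2) by \eqref{eq:onto}. Since $d-e=nm\ge3$, Proposition~\ref{prop:criterion} applies.
\end{proof}

\subsection{Covariants of odd order}

Take $\phi=\phi^{+}$ with $e$ odd, and assume $\nu^{+}>e$. The Fermat form now misses the $n$ pure monomials, so we add one more power. Put $x_{0}=x_{1}+\dotsb+x_{n}$ and
\begin{equation*}
  f_{1}=x_{0}^{d}+x_{1}^{d}+\dotsb+x_{n}^{d},\qquad
  \Psi_{f_{1}}(l)=\sum_{j=0}^{n}\Phi(l,x_{0},\dotsc,\widehat{x_{j}},\dotsc,x_{n}).
\end{equation*}
Fix $j$. Every term other than the $j$-th has $x_{j}$ among its arguments. By Lemma~\ref{lem:diagonal} and the symmetry of $\Phi$, such a term vanishes to order $\nu^{+}>e$ at $l=x_{j}$. So only the $j$-th term contributes to the derivatives of order $\le e$ at $x_{j}$. Moreover, $x_{j}$ has coordinates $\pm1$ in the basis $(x_{i})_{i\ne j}$. Lemma~\ref{lem:fermat} gives
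\begin{equation}\label{eq:mixed}
  D\phi_{f_{1}}\big(L_{e}(x_{j})\big)=\text{the span of the mixed monomials in }(x_{i})_{i\ne j}.
\end{equation}
This space has codimension $n$ in $W$.

Taking $j=0$, we see that $D\phi_{f_{1}}(V)$ contains all mixed monomials in $x_{1},\dotsc,x_{n}$. Given $i\ge1$ and taking $j\notin\{0,i\}$, we see that it also contains $x_{i}^{e-1}x_{0}$. This element is the sum of $x_{i}^{e}$ and of mixed monomials in $x_{1},\dotsc,x_{n}$. Hence
\begin{equation}\label{eq:dominant}
  D\phi_{f_{1}}(V)=W .
\end{equation}

\begin{prop}\label{prop:odd}
If $e$ is odd and $(n-1)m>2(e+n)$, then $\MM_{n,\,nm+e}$ is rational.
\end{prop}

\begin{proof}
We have $\nu^{+}>e$ and $e+n\le d$. By \eqref{eq:mixed}, \eqref{eq:dominant} and Lemma~\ref{lem:growth}, some subspace $L_{e+n}(p)$ satisfies (S2). It satisfies (S1) by Corollary~\ref{cor:affine}. As $d-e=nm\ge 3$, Proposition~\ref{prop:criterion} applies.
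\end{proof}

\subsection{Contravariants}

Take $\phi=\phi^{-}$. By the first part of Lemma~\ref{lem:fermat}, the equality \eqref{eq:onto} holds whatever the parity of $e$.

\begin{prop}\label{prop:contra}
If $m\ge e$ and $(n-1)m>3e$, then $\MM_{n,\,nm-e}$ is rational.
\end{prop}

\begin{proof}
The second hypothesis reads $\nu^{-}>2e$. So $L_{e}(p_{0})$ is a linear slice, by Corollary~\ref{cor:affine} and \eqref{eq:onto}. Moreover $d=\nu^{-}+m>2e\ge e+3$, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{rem}
For plane curves of degree $d=3m-4$, take $e=4$. The coefficients $c^{-}_{\alpha}$ are $84$, $-28$, $20$ and $4$, for $\alpha$ of type $(4,0,0)$, $(3,1,0)$, $(2,2,0)$ and $(2,1,1)$ respectively. The slice $p_{0}^{d-4}S^{4}E$ has dimension $15$, and (S1) holds as soon as $m\ge7$. The covariant used for these degrees in \cite{BB10} takes its values in the $45$-dimensional space of octics. The smaller target accounts for the gain in low degree.
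\end{rem}

\section{Rationality of the moduli spaces}
\label{sec:rationality}

\subsection{Hypersurfaces of arbitrary dimension}

\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic zero, let $n\ge3$, and let $d$ be prime to $n$. If $d\ge8n+12$, then $\MM_{n,d}$ is rational over $k$. When $n$ is odd, it suffices that $d\ge6n+15$.
\end{thm}

\begin{proof}
Let $e$ be the integer with $3\le e\le2n+2$ and $e\equiv d-nd\pmod{2n}$. Then $d=nm+e$, with $m\ge1$ and $m\equiv d\pmod2$. Hence $(n+1)m+e=d+m$ is even, and $e$ is prime to $n$. By this parity condition, $e$ is even when $n$ is odd. By coprimality, $e$ is odd when $n$ is even.

Suppose that $n$ is odd. The hypothesis $(n-1)m>2e$ of Proposition~\ref{prop:even} is equivalent to $d>e(3n-1)/(n-1)$. It holds because
\begin{equation*}
  \frac{e(3n-1)}{n-1}\le\frac{(2n+2)(3n-1)}{n-1}=6n+10+\frac{8}{n-1}<6n+15\le 8n+12 .
\end{equation*}

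Suppose that $n$ is even, so that $n\ge4$ and $e\le2n+1$. The hypothesis of Proposition~\ref{prop:odd} is equivalent to $d>e+2n(e+n)/(n-1)$. It holds because
\begin{equation*}
  e+\frac{2n(e+n)}{n-1}\le 2n+1+\frac{2n(3n+1)}{n-1}=8n+9+\frac{8}{n-1}<8n+12 . \qedhere
\end{equation*}
\end{proof}

\subsection{Curves, surfaces and threefolds}

For small $n$, the contravariants improve these bounds. Table~\ref{tab:low} gives, for each residue class, a degree $d$ and the parameters that reach it.

\begin{table}[h]
\begin{equation*}
\begin{array}{|c|c|c|c|c|c|}\hline
n&\text{class of }d&\text{Proposition}&e&m&\text{first degree}\\ \hline\hline
3&1\bmod 3&\ref{prop:even}&4&5&19\\
3&2\bmod 3&\ref{prop:contra}&4&7&17\\ \hline
4&1\bmod 8&\ref{prop:contra}&3&5&17\\
4&3\bmod 8&\ref{prop:contra}&9&11&35\\
4&5\bmod 8&\ref{prop:contra}&7&9&29\\
4&7\bmod 8&\ref{prop:contra}&5&7&23\\ \hline
5&1\bmod 5&\ref{prop:contra}&4&4&16\\
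5&2\bmod 5&\ref{prop:contra}&8&8&32\\
5&3\bmod 5&\ref{prop:even}&8&5&33\\
5&4\bmod 5&\ref{prop:even}&4&3&19\\ \hline
\end{array}
\end{equation*}
\caption{Parameters for hypersurfaces in $\PP^{2}$, $\PP^{3}$ and $\PP^{4}$.}
\label{tab:low}
\end{table}

\begin{thm}\label{thm:low}
Over any field of characteristic zero, the following spaces are rational:
\begin{enumerate}
\item $\MM_{3,d}$ for $d\ge17$ prime to $3$, and in particular for $d=20,23,26,32$;
\item $\MM_{4,d}$ for $d=17,23,25$ and for every odd $d\ge29$;
\item $\MM_{5,d}$ for every $d\ge29$ prime to $5$.
\end{enumerate}
\end{thm}

\begin{proof}
In each row of Table~\ref{tab:low}, $e$ is prime to $n$, condition \eqref{eq:parity} holds, and so do the inequalities of the proposition quoted. All of this remains true when $m$ is increased by $1$ for odd $n$, or by $2$ for even $n$. Each row therefore covers its residue class from the first degree onwards.
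\end{proof}

\section{Conclusion}
\label{sec:conclusion}

The moduli space of hypersurfaces is rational whenever the degree is prime to the number $n$ of variables and is at least $8n+12$. The proof rests on one covariant of degree $n+1$, obtained from a fixed point of $\GS_{n+1}$. Two kinds of cases are not settled here.
\begin{itemize}
\item When $\gcd(n,d)>1$, there is no frame (Remark~\ref{rem:coprime}), and Proposition~\ref{prop:criterion} has no direct analogue. If $n$ divides $d$, Theorem~\ref{thm:noname} shows that even stable rationality amounts, outside the case of plane cubics, to the corresponding classical problem for pairs of $n\times n$ matrices up to conjugation.
\item In small degree, the subspaces that satisfy (S1) by Corollary~\ref{cor:affine} are too small to satisfy (S2). For complex plane curves, the list \eqref{eq:list} is reduced to
\begin{equation*}
  d=6,\,7,\,8,\,11,\,12,\,14,\,15,\,16,\,18,\,24,\,48 .
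\end{equation*}
\end{itemize}

\appendix

\section{Polarization}
\label{app:polarization}

In characteristic zero, the powers $l^{d}$ span $S^{d}E$. For every polynomial map $F$ on $E$ which is homogeneous of degree $d$, there is a unique linear map $\widetilde F$ on $S^{d}E$ with $\widetilde F(l^{d})=F(l)$. Differentiating this identity at $p$, in the directions $h_{1},\dotsc,h_{j}$ with $j\le d$, gives
\begin{equation}\label{eq:polar}
  \partial_{h_{1}}\dotsm\partial_{h_{j}}F(p)=\frac{d!}{(d-j)!}\,\widetilde F\big(p^{d-j}h_{1}\dotsm h_{j}\big).
\end{equation}
The elements $p^{d-j}h_{1}\dotsm h_{j}$ with $j\le N$ span $L_{N}(p)$.

The same construction applies, one argument at a time, to a map $\Phi$ on $E^{n+1}$ which has degree $d$ in each argument. It yields the multilinear map $\widetilde\Phi$ with $\widetilde\Phi(l_{0}^{d},\dotsc,l_{n}^{d})=\Phi(l_{0},\dotsc,l_{n})$. By uniqueness, $\widetilde\Phi$ is symmetric and equivariant if $\Phi$ is.

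\section{Generically free actions}
\label{app:quoted}

An action is \emph{generically free} if all geometric points of some dense open set have trivial stabilizer. We have used the two results below, in characteristic zero.

\begin{thm}[\cite{MM64}; see \cite{Poo05}, which includes plane curves]\label{thm:generic}
Let $n\ge3$ and $e\ge3$, with $(n,e)\ne(3,3)$. Then $\PGL_{n}$ acts generically freely on the space of hypersurfaces of degree $e$ in $\PP^{n-1}$.
\end{thm}

\begin{thm}[No-name lemma, \cite{BK85,CS07}]\label{thm:noname}
Let a reductive group $\Gamma$ act generically freely on a geometrically integral variety $X$, and let $R$ be a representation of $\Gamma$ of dimension $r$. Then there are $r$ equivariant rational maps $X\dashrightarrow R$ whose values at a general point form a basis of $R$.
\end{thm}

\end{document}
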